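\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
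\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\title{Rational curves do not generate the Griffiths group\\ of a very general quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Clemens, the rational curves on a very general quintic threefold span an infinite-dimensional space of one-cycles modulo algebraic equivalence. We prove that they do not span all one-cycles: the quotient by their span is again infinite-dimensional, and every smooth elliptic quartic on the threefold has non-zero class in it. The obstruction comes from complex multiplication on an abelian surface which appears in a degeneration of the quintic.
\end{abstract}

\section*{Introduction}
\subsection*{One-cycles on the quintic}
Let $X\subset\PP^4$ be a smooth complex quintic threefold. We write $\Cyc(X)$ for the vector space of one-cycles on $X$ with rational coefficients, modulo algebraic equivalence. The cycles of degree zero are the homologically trivial ones, and they form the rational Griffiths group $\Griff(X)_\Q\subset\Cyc(X)$. We call $X$ \textit{very general} if it has an equation whose coefficients are algebraically independent over $\Q$.

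The first known elements of $\Griff(X)_\Q$ were made of rational curves. For $X$ very general, Griffiths \cite{Gri} found a non-zero class which is a difference of two lines, and Clemens \cite{Cle} proved that rational curves span a space of infinite dimension. This leaves the question of whether they span everything.

We show that they do not. By a \textit{rational curve} we mean any integral curve of geometric genus zero, with no restriction on its degree or singularities. Let $\Rat(X)\subset\Cyc(X)$ be the span of these curves.

\begin{theorem}[Theorem \ref{main}]\label{mainintro}
Let $X$ be a very general quintic threefold.
\begin{itemize}
\item[a)] No smooth curve of genus one and degree four on $X$ has its class in $\Rat(X)$. Such curves exist.
\item[b)] For every integer $d\geq1$, there is an integral curve on $X$ of geometric genus one and degree $3d+3$ whose class is not in the span of $\Rat(X)$ and of the curves of degree less than $2\sqrt d$.
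\item[c)] The vector space $\Cyc(X)/\Rat(X)$ has infinite dimension.
\end{itemize}
\end{theorem}

The degree in part a) is as small as possible.

\begin{example}
A general quintic has rational plane sections \cite{Vai}, so the class of a plane section lies in $\Rat(X)$. An integral curve of degree at most three is rational or is a plane cubic. A plane cubic is residual, in a plane section, to a cycle of degree two. Hence every curve of degree at most three on $X$ has its class in $\Rat(X)$.
\end{example}

\subsection*{Relation with earlier work}
On a smooth projective rationally connected complex variety, Tian and Zong \cite{TZ} proved that rational curves generate the Chow group of one-cycles. Theorem \ref{mainintro} shows that this fails for the simplest Calabi--Yau threefold, even with rational coefficients and modulo algebraic equivalence. Voisin \cite{Voi00} extended the infinite generation theorem of Clemens to very general non-rigid Calabi--Yau threefolds, using cycles on Noether--Lefschetz surfaces. That result does not compare these cycles with rational curves, and we know of no earlier result which decides the question for the quintic.

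Our invariant is a singularity of a normal function, in the sense of Green and Griffiths \cite{GG}, at a point where two boundary divisors meet. The detection of Griffiths classes by degenerations of this kind is developed in \cite{GGK,dA+}. The closest work is that of Sasaki \cite{Sas}, who obtains non-zero classes on threefolds from limits and singularities of normal functions. The use of graphs of complex multiplications as a source of Griffiths classes goes back to Schoen \cite{Sch}.

The degenerate quintic that we use is classical: it is the trisecant variety of the elliptic quintic scroll \cite{ADHPR,GP}. Hulek and Ranestad \cite{HR} study degenerate Calabi--Yau threefolds built from plane bundles over elliptic curves and their anticanonical abelian surfaces. Zahariuc \cite{Zah} studies curves on quintics by degenerating to the related secant variety of an elliptic curve. What is added here is a singularity which vanishes on all rational curves at once, together with curves on the general quintic for which it does not vanish.

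\subsection*{The proof of Theorem \ref{mainintro}}
To an elliptic curve $E$ one attaches a quintic $V$ which is double along a surface $\Sigma\cong E^{(2)}$. The preimage of $\Sigma$ in the normalization of $V$ is $E\times E$. If $E$ has complex multiplication, there is a class $c\in H^2(E\times E,\R)$ which is non-zero on the graph of a non-real endomorphism, but zero on every curve lying over a rational curve of $\Sigma$.

We deform the image of such a graph to a curve $Z$ on the general quintic. Near $\Sigma$ the quintic has local equation $\xi_+\xi_-=t$. Our family has loops along which $t$ stays real and positive, while $Z$ turns around the circle $|\xi_+|=\mathrm{constant}$. Thus $Z$ sweeps out a $3$-cycle. From $c$ we construct a cohomology class of degree three which is non-zero on this $3$-cycle, and zero on the $3$-cycles swept out by any given finite set of rational curves. An algebraically trivial cycle sweeps out a boundary, so $Z$ is not a combination of rational curves.

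\subsection*{Outline}
Section \ref{s1} collects general facts on cycles and loops. In Section \ref{s2} we describe the quintic $V$ and define its neutral curves (Definition \ref{defneutral}). Section \ref{s3} constructs the family of curves of genus one (Proposition \ref{family}). In Section \ref{s4} we construct the cohomology class (Proposition \ref{beta}) and deduce the theorem.

\tableofcontents

\section{Preliminaries}\label{s1}
Homology and cohomology have real coefficients. We write $W=H^0(\PP^4,\cO(5))$, a vector space of dimension $126$. Analytic parameter spaces are shrunk around their base points whenever necessary.

\subsection{Cycles swept out along a loop}
Let $B$ be a smooth irreducible variety with a morphism $B\to W$, such that the corresponding family of quintics $\cX_B\to B$ is smooth. By a \textit{family of cycles} we mean an integral combination $Z$ of subvarieties of codimension two in $\cX_B$ whose fibres over $B$ are curves.

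For a smooth loop $\gamma\colon S^1\to B$, the pullback $\cX_\gamma$ of $\cX_B$ is a compact oriented manifold of real dimension $7$.

\begin{definition}
The \textit{sweep} of $Z$ along $\gamma$ is the class $Z_\gamma\in H_3(\cX_\gamma)$ Poincar\'e dual to the pullback of $[Z]\in H^4(\cX_B)$.
\end{definition}

The sweep is additive in $Z$, and it can be represented in any neighbourhood of the support of $Z$ over $\gamma$. If $Z$ is the pushforward of a smooth family of curves, then $Z_\gamma$ is the pushforward of the fundamental class of the $3$-manifold formed by the curves over $\gamma$.

We use the following two standard facts.

\begin{theorem}[\cite{Gri}; see {\cite[Section 8.2]{Voi03}}]\label{griffiths}\mbox{}
\begin{itemize}
\item[i)] For quintics outside a countable union of proper subvarieties of $W$, the Abel--Jacobi map vanishes on algebraically trivial one-cycles.
\item[ii)] Let $Z$ be a family of homologically trivial cycles, and let $\mathbb H^3$ be the local system of the groups $H^3(X_b)$. The Leray component of $[Z]$ in $H^1(B,\mathbb H^3)$ is the class of the normal function of $Z$.
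\end{itemize}
\end{theorem}

\begin{lemma}\label{sweep}
Suppose that $B\to W$ is dominant and that all the cycles $Z_b$ are algebraically trivial. Then $Z_\gamma=0$ for every loop $\gamma$.
\end{lemma}
\begin{proof}
By i), the normal function of $Z$ vanishes on a dense subset of $B$, hence everywhere. By ii), the Leray components of $[Z]$ in degrees $0$ and $1$ on the base both vanish. Over a circle there are no other components.
\end{proof}

\subsection{Very general quintics}
An isomorphism of ground fields preserves degrees, geometric genera and algebraic equivalence. The next lemma therefore allows us to work with a geometric generic fibre.

\begin{lemma}\label{transport}
Let $K$ be the algebraic closure of a finitely generated extension of $\C$. Let $X_K$ be a quintic over $K$ whose coefficients are algebraically independent over $\Q$, and let $X$ be a very general complex quintic. There is a field isomorphism $K\to\C$ carrying $X_K$ to $X$. Given smooth elliptic quartics $Z_K\subset X_K$ and $Z\subset X$, it can be chosen to carry $Z_K$ to $Z$.
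\end{lemma}
\begin{proof}
Both fields are algebraically closed of the cardinality of the continuum. So any isomorphism between finitely generated subfields extends to an isomorphism $K\to\C$. This gives the first claim.

A smooth elliptic quartic is a complete intersection of type $(1,2,2)$. These curves form an irreducible variety of dimension $20$ over $\Q$, and each imposes $20$ independent conditions on quintics. The pairs consisting of such a curve and a quintic form vanishing on it therefore form an irreducible $\Q$-variety of dimension $126$. A pair whose form has algebraically independent coefficients lies over its generic point. The second claim follows.
\end{proof}

\subsection{Small loops on a covering}
The curves in a hypothetical relation will be defined only on some covering of our parameter space. We need to find suitable loops on any such covering.

\begin{lemma}\label{loops}
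Let $S$ be a polydisc with centre $s_0$, and let $\rho,\eta$ be two of its coordinates, vanishing at $s_0$. Let $S\to I$ be a holomorphic map with Zariski dense image in an irreducible variety. Let $B\to I$ be proper, surjective and generically finite, and let $I^\circ\subset I$ be a dense Zariski open subset.

Then there is a point $(s_0,b_0)\in S\times_IB$ each of whose neighbourhoods contains a smooth loop $\gamma$ such that:
\begin{itemize}
\item[i)] $\gamma$ lies over $I^\circ$;
\item[ii)] $\rho^2\eta^3$ is real and positive on $\gamma$;
\item[iii)] $\rho\eta$ has non-zero winding number on $\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $B$ is finite over $I^\circ$. Choose a linear section $S_2\subset S$ through $s_0$ on which $\rho,\eta$ are coordinates and which meets the preimage of $I^\circ$. Take a component of $S_2\times_IB$ which surjects onto $S_2$, and resolve its singularities. We obtain a smooth surface $\widetilde S$, proper and surjective over $S_2$, with a map to $B$. We can arrange that the preimages of $I\setminus I^\circ$ and of $\{\rho\eta=0\}$ lie in a normal crossing divisor.

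Lift the points $(\rho,\eta)=(j^{-1},j^{-\sqrt2})$ to $\widetilde S$, for large integers $j$. By properness, a subsequence converges to a point over $s_0$. Let $b_0$ be its image in $B$. Choose coordinates $z_1,z_2$ at the limit point such that the divisor is contained in $\{z_1z_2=0\}$. Up to units, $\rho$ and $\eta$ are monomials in $z_1,z_2$, with non-zero exponent vectors $\mathbf a,\mathbf b$.

If $\mathbf a$ and $\mathbf b$ were proportional, then $\rho^p/\eta^q$ would be a unit for some positive integers $p,q$. Our sequence excludes this. Hence $2\mathbf a+3\mathbf b$ and $\mathbf a+\mathbf b$ are linearly independent. Choose $(v_1,v_2)\in\Z^2$ orthogonal to the first of these vectors and not to the second. After multiplying a coordinate by a unit, we may assume that $\rho^2\eta^3$ is exactly a monomial. The loops
\[
(z_1,z_2)=(\varepsilon e^{iv_1\vartheta},\varepsilon e^{iv_2\vartheta}),\qquad 0\leq\vartheta\leq2\pi,
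\]
have the required properties for small $\varepsilon>0$.
\end{proof}

\section{The trisecant quintic}\label{s2}
\subsection{Construction and local equation}
Let $E$ be a complex elliptic curve, and let $\cG$ be a stable vector bundle of rank $2$ and degree $5$ on $E$. By stability and Riemann--Roch, for an effective divisor $D$ of degree $0,1,2,3$ we have respectively
\begin{equation}\label{h0}
h^0(\cG(-D))=5,\ 3,\ 1,\ 0.
\end{equation}
Identify $\PP^4$ with the space of lines in $H^0(\cG)$, and put
\[
Y=\{(x,[s])\in E\times\PP^4: s(x)=0\}.
\]
This is a $\PP^2$-bundle over $E$. Let $\nu\colon Y\to V\subset\PP^4$ be the projection onto its image.

By \eqref{h0}, a non-zero section has at most two zeros, counted with multiplicity, and every effective divisor of degree two is the zero divisor of a unique point of $\PP^4$. These points form a surface $\Sigma\subset V$. So $\nu$ is finite and birational. The hypersurface $V$ has degree five, since the line through two general sections $s,s'$ meets it in the points corresponding to the zeros of $s\wedge s'$.

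We write $A=E\times E$, with diagonal $\Delta$ and involution $\sigma(x,y)=(y,x)$. Let $\pi\colon A\to\Sigma$ send $(x,y)$ to the section vanishing at $x$ and $y$. The map $(\pr_1,\pi)$ identifies $A$ with $\nu^{-1}(\Sigma)$.

We also need to vary $E$. Let $E_\tau$, for $\tau$ in a disc $\D$, be a deformation of $E=E_0$ with non-zero Kodaira--Spencer class. The bundle $\cG$ extends to a family of stable bundles $\cG_\tau$. After trivializing the bundle of spaces $H^0(\cG_\tau)$, we obtain $\Sigma_\tau\subset V_\tau\subset\PP^4$. We choose equations $Q_\tau\in W$ for $V_\tau$ depending holomorphically on $\tau$.

\begin{lemma}\label{local}
Near any point of $\Sigma$ there are coordinates $(m,\theta,\xi,\zeta)$ on $\PP^4$, depending holomorphically on $\tau$, such that
\[
V_\tau=\{\zeta^2-\theta\xi^2=0\},\qquad \Sigma_\tau=\{\xi=\zeta=0\}.
\]
Over this chart, $Y_\tau$ has coordinates $(m,r,\xi)$, with $\theta=r^2$ and $\zeta=r\xi$. The surface $A_\tau$ is $\{\xi=0\}$, and its diagonal is $\{\xi=r=0\}$.
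\end{lemma}
\begin{proof}
Suppose first that $s_0$ has a double zero. Choose a coordinate $z$ centred there, and a frame of $\cG$ in which the first component of $s_0$ vanishes to order exactly two. For $s$ near $s_0$, Weierstrass preparation writes the first component as a unit times $(z-m)^2-\theta$. Write the remainder of the second component modulo this polynomial as $\zeta-\xi(z-m)$. A variation of $s_0$ is killed by the differentials of all four functions exactly when it vanishes modulo $z^2$. By \eqref{h0}, it is then a multiple of $s_0$. So the four functions are coordinates on $\PP^4$, and the assertions follow on putting $r=z-m$.

Suppose now that $s_0$ has two distinct zeros. At each of them choose a frame in which the first component has a simple zero. To a nearby section attach the two positions of these zeros, and the values there of the second components. By \eqref{h0} these are again coordinates. They exhibit $V$ as two smooth branches crossing transversally along $\Sigma$, which is the stated model at a point with $\theta\neq0$.

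Both constructions are holomorphic in $\tau$.
\end{proof}

In particular $\Sigma$ is smooth and equal to $A/\sigma$. A point of $A\setminus\Delta$ determines a branch $r$ of $\sqrt\theta$ near its image, and hence functions
\begin{equation}\label{xipm}
\xi_+=\zeta+r\xi,\qquad \xi_-=\zeta-r\xi
\end{equation}
defining the two branches of $V_\tau$. Applying $\sigma$ to the point exchanges them.

Let $N$ be the normal bundle of $\Sigma$ in $\PP^4$, and $L$ the normal bundle of $A$ in $Y$. By Lemma \ref{local}, $d\nu$ makes $L$ a subbundle of $\pi^*N$, spanned locally by $(\xi,\zeta)=(1,r)$. We write $H$ for the hyperplane class and its pullbacks.

\begin{lemma}\label{classes}
We have $L\cong\pi^*\cO(3)\otimes\pr_1^*(\det\cG)^{-1}$. If $A_1,A_2,A_+$ are fibres of the maps $x,y,x+y\colon A\to E$, then $H$ is numerically equivalent on $A$ to $A_1+A_2+2A_+$.
\end{lemma}
\begin{proof}
The variety $Y$ is the bundle of lines in the kernel of $H^0(\cG)\otimes\cO_E\to\cG$. The Euler sequence gives $\det T_Y\cong\cO(3)\otimes(\det\cG)^{-1}$. Since $T_A$ is trivial, $L\cong\det T_Y|_A$.

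Evaluation on the divisor of a point of $A$ is a surjection from $H^0(\cG)\otimes\cO_A$ onto an extension of $\pr_1^*\cG$ by $\pr_2^*\cG(-\Delta)$. Its kernel is $\pi^*\cO(-1)$. Hence $H\equiv5A_1+5A_2-2\Delta$. Now use $\Delta+A_+\equiv2A_1+2A_2$.
\end{proof}

\subsection{Cohomology in degree four}
Put $\cE=\pi_*\R_A/\R_\Sigma$, and regard it as a sheaf on $V$. Taking the difference of the values on the two sheets identifies $H^i(\Sigma,\cE)$ with the $\sigma$-anti-invariant part $H^i(A)^-$. The same holds for compactly supported cohomology over any open subset of $\Sigma$.

Let $\Pi_1\subset V$ be the plane which is the image of a fibre of $Y\to E$. Let $\Pi_2\subset V$ be a general hyperplane section.

\begin{lemma}\label{H4}
The restriction map $H^4(V)\to H^4(\Pi_1)\oplus H^4(\Pi_2)$ is injective.
\end{lemma}
\begin{proof}
The sequence $0\to\R_V\to\nu_*\R_Y\to\cE\to0$ gives an exact sequence
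\[
H^3(Y)\to H^3(A)^-\to H^4(V)\to H^4(Y).
\]
The class $H$ is ample and $\sigma$-invariant on $A$. By the hard Lefschetz theorem, every element of $H^3(A)^-$ has the form $H\cdot(\pr_1^*\alpha-\pr_2^*\alpha)$ with $\alpha\in H^1(E)$. This is the image of $H\cdot\alpha\in H^3(Y)$. So $H^4(V)$ injects into $H^4(Y)$. Finally, $H_4(Y)$ is spanned by a fibre and a divisor of class $H$, and these map onto $\Pi_1$ and $\Pi_2$.
\end{proof}

\subsection{Neutral curves}
From now on we assume that $E$ has complex multiplication. We regard $\End(E)$ as a subring of $\C$, and put
\[
b(E)=2\min\{|\alpha|:\alpha\in\End(E),\ \alpha\notin\R\}.
\]
In flat coordinates $x,y$ on $A$, define
\[
c=[dx\wedge d\bar y+d\bar x\wedge dy]\in H^2(A)^-.
\]

\begin{definition}\label{defneutral}
An integral curve $C\subset V$ is \textit{neutral} if $c$ has degree zero on every integral curve in $\pi^{-1}(C\cap\Sigma)$.
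\end{definition}

Curves not contained in $\Sigma$ are neutral. So is the curve $\Pi_1\cap\Sigma$, whose preimage consists of a fibre of each projection.

\begin{lemma}\label{neutral}
An integral curve $C\subset\Sigma$ is neutral in each of the following cases:
\begin{itemize}
\item[i)] $\pi^{-1}(C)$ is irreducible;
\item[ii)] $C$ is rational;
\item[iii)] $\deg C<b(E)$.
\end{itemize}
On the other hand, $c$ has non-zero degree on the graph of any non-real endomorphism of $E$.
\end{lemma}
\begin{proof}
Case i) holds because $c$ is anti-invariant. A rational curve is contracted by the sum map $\Sigma\to E$, so its preimage is a translate of $A_+$. Thus ii) follows from i).

The class $c$ vanishes on the fibres of the two projections. Let $C'\subset A$ be any other integral curve, of degrees $d_1,d_2$ over the factors. As a correspondence, it induces an endomorphism $\alpha$ of $E$ with
\[
\int_{C'}dy\wedge d\bar x=\alpha\int_Edx\wedge d\bar x,
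\qquad\text{hence}\qquad
\int_{C'}c=(\bar\alpha-\alpha)\int_Edx\wedge d\bar x.
\]
This proves the last assertion. Suppose that $C$ is not neutral. By i), it is the birational image of a curve $C'$ for which $\alpha$ is not real. The Cauchy--Schwarz inequality and Lemma \ref{classes} give
\[
b(E)\leq2|\alpha|\leq2\sqrt{d_1d_2}\leq d_1+d_2\leq H\cdot C'=\deg C.\qedhere
\]
\end{proof}

\section{Deforming the graph of a complex multiplication}\label{s3}
\subsection{The space of maps}
Fix a non-real $u\in\End(E)$. For small $a\in\C$ define
\[
f_a\colon E\to\Sigma\subset\PP^4,\qquad f_a(x)=\pi(x,ux+a),
\]
and put $f=f_0$. This map is an immersion, because its composition with the sum map is \'etale. It is birational onto its image, because $u^2\neq1$. By Lemma \ref{classes}, its degree is
\begin{equation}\label{degree}
e=1+|u|^2+2|1+u|^2.
\end{equation}
The graph of $u$ meets $\Delta$ transversally, over the set $P=\ker(1-u)\subset E$. Let $k$ be the cardinality of $P$. The pullback of $L$ to the translated graph is the line bundle
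\begin{equation}\label{La}
L_a\cong f_a^*\cO(3)\otimes(\det\cG)^{-1}.
\end{equation}
It is a subbundle of $f_a^*N$, of degree $\ell=3e-5>0$.

Recall that if an immersion of a compact curve into a fibre of a smooth family has normal bundle with vanishing $H^1$, then its deformation space is smooth over the base, with relative tangent space $H^0$ of the normal bundle \cite{Hor}. Here the curve is allowed to vary.

The normal bundle of $f$ in $\PP^4$ has degree $5e$ and is a quotient of $f^*\cO(1)^{\oplus5}$. So the pairs $(\tau,g)$, with $\tau\in\D$ and $g$ a deformation of $f$ in $\PP^4$, form a smooth germ $\cM$ of dimension $5e+1$. The normal bundle of $f$ in $\Sigma$ has degree $k>0$, since $\pi^*K_\Sigma=-\Delta$. So the pairs for which $g$ maps into $\Sigma_\tau$ form a submanifold $\cM_0\subset\cM$ of dimension $k+1$, smooth over $\D$. Its normal space at $(\tau,g)$ is $H^0(g^*N_\tau)$, where $N_\tau$ is the normal bundle of $\Sigma_\tau$.

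We can therefore choose coordinates
\[
(a,\delta,w,w')\in\C\times\C^k\times\C^\ell\times\C^{5e-k-\ell}
\]
on $\cM$ with the following properties:
\begin{itemize}
\item $\cM_0=\{w=w'=0\}$, and $\tau$ is the first coordinate $\delta_1$ of $\delta$;
\item the point $(a,0,0,0)$ is the pair $(0,f_a)$;
\item at that point, the $w$-directions correspond to $H^0(L_a)\subset H^0(f_a^*N)$.
\end{itemize}

\subsection{The leading term of the equation}
The spaces $H^0(g^*\cO(5))$ form a vector bundle of rank $5e$ on $\cM$, which we trivialize. We want to solve the equation
\begin{equation}\label{incidence}
g^*Q_\tau+t\,g^*F=0,\qquad F\in W,\ t\in\C.
\end{equation}
By Lemma \ref{local}, the section $g^*Q_\tau$ vanishes to order two along $\cM_0$. Its quadratic term $q_{a,\delta}(w,w')$ is computed pointwise on the curve: on a normal vector field with local components $(\xi,\zeta)$, its value is $U\cdot(\zeta^2-\theta\xi^2)$, where $U$ is a unit independent of the vector field. In particular $q_{a,0}(w,0)=0$.

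Introduce two parameters $\rho,\eta$ and make the substitution
\begin{equation}\label{subst}
\delta=\eta\epsilon,\qquad w=\rho\eta\,n,\qquad w'=\rho\eta^2n',\qquad t=\rho^2\eta^3.
\end{equation}
The quadratic term becomes $\rho^2\eta^2q_{a,\eta\epsilon}(n,\eta n')$, which is divisible by $t$. The higher terms are divisible by $\rho^3\eta^3=\rho t$. After division by $t$, equation \eqref{incidence} is thus a holomorphic equation in $(a,\epsilon,n,n',F,\rho,\eta)$. At $\rho=\eta=0$ it reads
\begin{equation}\label{leading}
D_{a,n}(\epsilon,n')+f_a^*F=0,\qquad
D_{a,n}(\epsilon,n')=\frac{d}{d\eta}\Big|_{\eta=0}q_{a,\eta\epsilon}(n,\eta n').
\end{equation}
The map $D_{a,n}$ is linear. We regard $n$ as a section of $L_a$, and fix trivializations of all line bundles at the points of $P$.

\begin{lemma}\label{linear}\mbox{}
\begin{itemize}
\item[i)] The section $D_{a,n}(\epsilon,n')$ is the product of $n$ and a section of $f_a^*\cO(5)\otimes L_a^{-1}$ depending holomorphically on $(a,\epsilon,n,n')$.
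\item[ii)] There is a linear isomorphism $\lambda\colon\C^k\to\C^P$ such that
\[
D_{0,n}(\epsilon,n')(p)=\lambda_p(\epsilon)\,n(p)^2\qquad\text{for all }p\in P.
\]
\item[iii)] If $n\in H^0(L_0)$ has no zero on $P$, then $D_{0,n}$ is an isomorphism onto the space of sections of $f^*\cO(5)$ divisible by $n$.
\end{itemize}
\end{lemma}
\begin{proof}
We compute in the coordinates of Lemma \ref{local}, with a dot denoting the derivative at $\eta=0$. At $\eta=0$ we have $\theta=r^2$ and $\zeta=r\xi$ along the curve, and $\xi$ is the expression of $n$ in a frame of $L_a$. Hence
\begin{equation}\label{Dlocal}
D_{a,n}(\epsilon,n')=U\xi\,\bigl(2r(\dot\zeta-r\dot\xi)-\dot\theta\,\xi\bigr).
\end{equation}
This proves i). For $a=0$, the function $r$ has a simple zero at each $p\in P$. We get the formula in ii), with $\lambda_p(\epsilon)$ a fixed non-zero multiple of $\dot\theta(p)$. Note that $\dot\theta$ is determined by the deformation inside $\cM_0$, that is, by $\epsilon$.

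To finish ii), it suffices to show that $\lambda$ is injective. Suppose that $\dot\theta$ vanishes on $P$. Then the equation $2r\dot r=\dot\theta$ has a unique holomorphic solution in each chart. So the first order deformation of $f$ given by $\epsilon$ lifts to a deformation of the graph of $u$ in $E_\tau\times E_\tau$. Its first projection remains an isomorphism. Thus $u$ extends to a self-map of the first order deformation of $E$ with parameter $\epsilon_1$. If $\kappa\in H^1(T_E)$ is the class of this deformation, then $du(\kappa)=u^*\kappa$, which says $u\kappa=\bar u\kappa$. Since $u$ is not real, $\kappa=0$ and $\epsilon_1=0$. Now a first order deformation of a self-map of the fixed curve $E$ is a translation. Our deformation is therefore tangent to the $a$-axis, and $\epsilon=0$.

For iii), suppose that $D_{0,n}(\epsilon,n')=0$. By ii), $\epsilon=0$. Then $(\dot\xi,\dot\zeta)$ are the components of the normal field $n'$, and \eqref{Dlocal} gives $\dot\zeta=r\dot\xi$. This means that $n'\in H^0(L_0)$, so $n'=0$ by the choice of coordinates. Hence $D_{0,n}$ is injective. Its source has dimension $5e-\ell$, and so does $H^0(f^*\cO(5)\otimes L_0^{-1})$.
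\end{proof}

\subsection{The choice of a smoothing direction}
\begin{lemma}\label{nonplanar}
The curve $f(E)$ does not lie in a plane.
\end{lemma}
\begin{proof}
Suppose that it lies in the plane given by a three-dimensional subspace $M\subset H^0(\cG)$. Take a general $x\in E$, and $x'$ with $ux'=x$. Then $f(x)$ and $f(x')$ are distinct, and the corresponding sections both vanish at $x$. So $M$ generates a subsheaf of rank one of $\cG$. This subsheaf has three independent sections, hence degree at least three, which contradicts stability.
\end{proof}

\begin{lemma}\label{F0}
There are a quintic form $F_0$ and a solution $(0,\epsilon_0,n_0,n_0')$ of \eqref{leading} for $F=F_0$ such that:
\begin{itemize}
\item[i)] $\Sigma\cap\{F_0=0\}$ is a finite union of neutral curves;
\item[ii)] the first coordinate of $\epsilon_0$ is non-zero;
\item[iii)] $n_0\neq0$, and if $n$ is restricted to an affine hyperplane containing $n_0$ but not $0$, the differential of the left side of \eqref{leading} with respect to $(a,\epsilon,n,n')$ is invertible at this solution.
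\end{itemize}
\end{lemma}
\begin{proof}
Let $h$ be a general section of $\det\cG$, with zeros $z_1,\ldots,z_5$. Any four of these are general points of $E$. Thus the $z_i$ avoid $P$, each is the only preimage of $f(z_i)$, and by Lemma \ref{nonplanar} any four of the points $f(z_i)$ are linearly independent. The five points are then projectively equivalent to the coordinate points of $\PP^4$, or to the standard frame of a hyperplane. In both cases they are cut out by quadrics as a scheme. So the space $\Lambda$ of cubics through them embeds the blow-up of $\PP^4$ at these points.

For $G\in\Lambda$, write $G(x,a)$ for $G(f_a(x))$ in a local trivialization. Consider the linear forms on $\Lambda$
\begin{equation}\label{forms}
G(p,0)\quad(p\in P),\qquad \partial_xG(z_i,0),\quad \partial_aG(z_i,0)\quad(1\leq i\leq5).
\end{equation}
The map $f$ is injective on $P$, and $(x,a)\mapsto f_a(x)$ is an immersion at each $(z_i,0)$. So these forms are evaluations at distinct points of the blow-up. They are therefore non-zero and pairwise non-proportional.

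Choose a general quadric $G'$, then a general $G\in\Lambda$, and put
\[
F_0=GG',\qquad n_0=f^*G/h\in H^0(L_0).
\]
By Bertini's theorems, the zero loci of $G$ and of $G'$ on $A$ are irreducible curves, and $f^*F_0$ has simple zeros, none of them in $P$. Lemma \ref{neutral} gives i). Since $n_0$ divides $f^*F_0$, Lemma \ref{linear} gives a unique $(\epsilon_0,n_0')$ solving \eqref{leading}.

By part ii) of that lemma, the first coordinate of $\epsilon_0$ is
\[
\sum_{p\in P}\kappa_p\,\frac{h(p)^2\,G'(f(p))}{G(p,0)},
\]
where the constants $\kappa_p$ are independent of $G$ and not all zero. As a rational function of $G$, this sum has a pole, because the forms \eqref{forms} are pairwise non-proportional. So it is non-zero for general $G$, which proves ii).

For iii), let $z_i(a)$ be the zero of $f_a^*G$ near $z_i$. In the flat coordinate on $E$,
\begin{equation}\label{abel}
\sum_{i=1}^5z_i'(0)=-\sum_{i=1}^5\frac{\partial_aG(z_i,0)}{\partial_xG(z_i,0)}.
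\end{equation}
This rational function of $G$ also has a pole, so it is non-zero for general $G$.

Now take a vector $(\dot a,\dot\epsilon,\dot n,\dot n')$ in the kernel of the differential. By Lemma \ref{linear} i), $n$ divides $f_a^*F_0$ to first order along this vector. The zeros of $f^*F_0$ are simple, so to first order
\[
\operatorname{div}(n)=\operatorname{div}(f_a^*G)-\sum_i[z_i(a)].
\]
By \eqref{La}, the divisor $\sum_i[z_i(a)]$ then remains in the fixed class $\det\cG$ to first order. Abel's theorem gives $\dot a\sum_iz_i'(0)=0$, and hence $\dot a=0$ by \eqref{abel}. The divisor of $n$ is now constant to first order. So $\dot n$ is a multiple of $n_0$, and the restriction on $n$ forces $\dot n=0$. Finally, $\dot\epsilon=\dot n'=0$ by Lemma \ref{linear} iii). The differential is injective, and there are $5e$ unknowns and $5e$ equations.
\end{proof}

\subsection{The family}
We keep the form $F_0$ of Lemma \ref{F0}.

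\begin{proposition}\label{family}
There is a polydisc $S\subset W\times\C^2$, with coordinates $(F,\rho,\eta)$ and centre $s_0=(F_0,0,0)$, and a holomorphic map $(\tau,g)\colon S\to\cM$ sending $s_0$ to $(0,f)$, with the following properties. Put $t=\rho^2\eta^3$.
\begin{itemize}
\item[i)] For every $s\in S$, the map $g_s$ is birational onto a curve $Z_s$ contained in the quintic $\{Q_\tau+tF=0\}$.
\item[ii)] The forms $Q_\tau+tF$, for $s\in S$, fill a subset of $W$ with non-empty interior.
\item[iii)] Let $x\in E\setminus P$ satisfy $F_0(f(x))\neq0$, and let $\xi_+$ be the function \eqref{xipm} attached to the point $(x,ux)\in A$. Near $x$ in the total space of the family of curves, the pullback of $\xi_+$ is $\rho\eta$ times a unit.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{F0} iii) and the implicit function theorem, equation \eqref{incidence}, divided by $t$, can be solved for $(a,\epsilon,n,n')$ as holomorphic functions of $(F,\rho,\eta)$ near $s_0$. The substitution \eqref{subst} gives the map to $\cM$. A small deformation of an immersion which is birational onto its image has the same property. This proves i).

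We have $\tau=\eta\epsilon_1$, and $\epsilon_1$ is a unit by Lemma \ref{F0} ii). Put $\rho'=\rho\epsilon_1^{-3/2}$. Then $(F,\rho',\tau)$ are coordinates at $s_0$, and $t=\rho'^2\tau^3$. Fixing non-zero values of $\rho'$ and $\tau$ and varying $F$ proves ii).

On the universal curve over $\cM$, the pullback of $\xi_+$ vanishes over $\cM_0$. So it lies in the ideal of the coordinates $w,w'$. After the substitution it is divisible by $\rho\eta$. The value of the quotient at $x$ is $d\xi_+(n_0(x))$, which is $2r\,n_0(x)$ in the local frame of $L_0$. Here $r\neq0$ because $x\notin P$, and $n_0(x)\neq0$ because $n_0$ divides $f^*F_0$. This proves iii).
\end{proof}

\section{An obstruction to generation by rational curves}\label{s4}
\subsection{The cohomology of the nearby quintics}
Consider the total space
\[
\cX=\{(p,\tau,F,t)\in\PP^4\times\D\times W\times\C:\ Q_\tau(p)+tF(p)=0\}.
\]
We identify $V$ with its fibre over $(0,F_0,0)$. Let $j\colon\cX^+\to\cX$ be the inclusion of the open set $\{\re t>0\}$, and put
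\[
\Psi=(Rj_*\R)|_V.
\]
The cohomology of a compact set is the direct limit of the cohomologies of its neighbourhoods \cite[Chapter II]{KS}. So for every closed $T\subset V$ we have
\begin{equation}\label{limit}
H^i(T,\Psi)=\varinjlim_{U}H^i(U\cap\cX^+),
\end{equation}
where $U$ runs over the open neighbourhoods of $T$ in $\cX$. We shall need to know $\Psi$ only away from a curve.

\begin{lemma}\label{stalks}
Let $T\subset V$ be a closed subset containing $\pi(\Delta)$ and $\Sigma\cap\{F_0=0\}$. On $V\setminus T$ we have $\mathcal H^0\Psi=\R$ and $\mathcal H^1\Psi\cong\cE$, and the other cohomology sheaves vanish. The generator of $\cE$ given by a point of $A$ corresponds to the class of $\frac1{2\pi}d\arg\xi_+$.
\end{lemma}
\begin{proof}
At a point of $V\setminus\Sigma$, the projection of $\cX$ to $\D\times W\times\C$ is a submersion. There $\cX^+$ is locally contractible, being the product of a ball and a half-disc.

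At a point of $\Sigma\setminus T$, the form $F_0$ does not vanish. After multiplying $\xi_-$ by a unit, the equation of $\cX$ becomes $\xi_+\xi_-=t$. The subset $\{\re(\xi_+\xi_-)>0\}$ of a polydisc has the homotopy type of a circle. Its first cohomology is generated by $[d\arg\xi_+]=-[d\arg\xi_-]$. These classes do not change when the functions are multiplied by units, and $\sigma$ exchanges the two functions. This gives the identification with $\cE$.
\end{proof}

\subsection{A class which ignores neutral curves}
Trivialize the family of curves of Proposition \ref{family} as a differentiable family. The maps $g_s$, together with $(\tau,F,t)$, then give a continuous map
\[
\varphi\colon E\times S\to\cX
\]
which restricts to $f$ over $s_0$. Put $S^+=\{\re(\rho^2\eta^3)>0\}\subset S$, so that $\varphi^{-1}(\cX^+)=E\times S^+$. The set $S^+$ has the homotopy type of the circle on which $(\arg\rho,\arg\eta)=(3\vartheta,-2\vartheta)$. The function $\rho\eta$ has winding number one on this circle. So $H^1(S^+)$ is generated by $\chi=[\frac1{2\pi}d\arg(\rho\eta)]$.

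\begin{proposition}\label{beta}
Let $T_0\subset V$ be a finite union of neutral curves. There are an open neighbourhood $U$ of $V$ in $\cX$ and a class $\beta\in H^3(U\cap\cX^+)$ such that:
\begin{itemize}
\item[i)] $\beta$ restricts to zero on $U_0\cap\cX^+$, for some neighbourhood $U_0\subset U$ of $T_0$;
\item[ii)] if $\gamma$ is a loop in $S^+$, close enough to $s_0$, on which $\rho\eta$ has non-zero winding number, then $\langle\beta,\varphi_*[E\times\gamma]\rangle\neq0$.
\end{itemize}
\end{proposition}
\begin{proof}
Put
\[
T=T_0\cup\pi(\Delta)\cup\bigl(\Sigma\cap\{F_0=0\}\bigr)\cup(\Sigma\cap\Pi_1)\cup(\Sigma\cap\Pi_2).
\]
All components of $T$ are neutral curves, by Lemmas \ref{neutral} and \ref{F0}. For the last term we use that a general hyperplane section of $\Sigma$ has irreducible preimage in $A$. Write $V^\circ,\Sigma^\circ,A^\circ$ for the complements of $T$ and its preimages in $V,\Sigma,A$.

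By neutrality, $c$ restricts to zero in $H^2(A\setminus A^\circ)$. So it lifts to $H^2_c(A^\circ)$. Taking the anti-invariant part of a lift, we obtain
\[
c^\circ\in H^2_c(A^\circ)^-=H^2_c(\Sigma^\circ,\cE).
\]
Lemma \ref{stalks} gives an exact sequence
\[
H^3_c(V^\circ,\Psi)\longrightarrow H^2_c(\Sigma^\circ,\cE)\overset{\partial}{\longrightarrow}H^4_c(V^\circ).
\]
Since $T$ is a curve, $H^4_c(V^\circ)=H^4(V)$, and likewise $H^4_c(\Pi_i\setminus T)=H^4(\Pi_i)$.

The sequence is compatible with restriction to the closed subset $\Pi_i\setminus T$ of $V^\circ$. This subset is disjoint from $\Sigma^\circ$, so the middle term vanishes there. Hence $\partial c^\circ$ restricts to zero on $\Pi_1$ and on $\Pi_2$. By Lemma \ref{H4}, $\partial c^\circ=0$.

Choose $\beta^\circ\in H^3_c(V^\circ,\Psi)$ mapping to $c^\circ$, and let $\beta$ be its image in $H^3(V,\Psi)$. By construction $\beta$ restricts to zero in $H^3(T,\Psi)$. Applying \eqref{limit} to $V$ and to $T$ gives $U$, $U_0$ and property i).

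We turn to ii). Let $\Psi'$ be the complex on $E=E\times\{s_0\}$ defined from the inclusion $E\times S^+\subset E\times S$, in the same way as $\Psi$. Its cohomology sheaves are the constant sheaves $\R$ and $\R\chi$, in degrees $0$ and $1$. Pullback by $\varphi$ gives a morphism $f^{-1}\Psi\to\Psi'$.

The curve $f(E)$ is not neutral, so $E^\circ=f^{-1}(\Sigma^\circ)$ is the complement of a finite set. On $E^\circ$, the lift $x\mapsto(x,ux)$ of $f$ provides a generator of $f^{-1}\cE$. By Lemma \ref{stalks} and Proposition \ref{family} iii), the map on $\mathcal H^1$ sends this generator to $\chi$. Moreover,
\[
H^3_c(E^\circ,\Psi')=H^2_c(E^\circ)\otimes\R\chi\ \overset{\sim}{\longrightarrow}\ H^2(E)\otimes\R\chi=H^3(E,\Psi').
\]
Thus the pullback of $\beta^\circ$ is determined by $c^\circ$. After shrinking $S$, we obtain
\[
\varphi^*\beta=\pm\,(1,u)^*c\otimes\chi\qquad\text{in }H^3(E\times S^+).
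\]
The class $(1,u)^*c$ is non-zero by Lemma \ref{neutral}. This proves ii).
\end{proof}

\subsection{Curves outside the span of the rational curves}
Let $\Chow$ denote the Chow variety of one-cycles in $\PP^4$. Let $I$ be the Zariski closure of the image of
\[
S\to\Chow\times W,\qquad s\mapsto(Z_s,\,Q_\tau+tF).
\]
It is irreducible, because $S$ is a connected manifold. It dominates $W$ by Proposition \ref{family} ii). Let $K$ be an algebraic closure of $\C(I)$, and let $Z_K\subset X_K$ be the corresponding cycle and quintic.

The coefficients of $X_K$ are algebraically independent. The cycle $Z_K$ is an integral curve of geometric genus one and degree $e$, since this constructible condition holds on a Zariski dense subset of $I$. For the same reason, $Z_K$ is smooth if $f$ is an embedding.

\begin{proposition}\label{norelation}
No non-zero multiple of $Z_K$ is algebraically equivalent on $X_K$ to an integral combination of rational curves and curves of degree less than $b(E)$.
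\end{proposition}
\begin{proof}
Suppose that $mZ_K-\sum_im_iR_i$ is algebraically trivial, where $m\neq0$ and each $R_i$ is rational or has degree less than $b(E)$. The curves and the equivalence are defined over a finite extension of $\C(I)$. We can therefore find an irreducible variety $B$, a proper, surjective and generically finite morphism $B\to I$, and morphisms $B\to\Chow$, $b\mapsto R_{i,b}$, extending the $R_i$.

There is a dense open $I^\circ\subset I$ whose preimage $B^\circ$ is smooth and such that, for all $b\in B^\circ$, the quintic $X_b$ is smooth and $mZ_b-\sum_im_iR_{i,b}$ is algebraically trivial on it. By Lemma \ref{sweep},
\begin{equation}\label{relation}
mZ_\gamma=\sum_im_i(R_i)_\gamma\qquad\text{in }H_3(\cX_\gamma)
\end{equation}
for every loop $\gamma$ in $B^\circ$.

Let $b_0\in B$ be the point given by Lemma \ref{loops}. The quintic over $b_0$ is $V$. Let $T_0\subset V$ be the union of the supports of the cycles $R_{i,b_0}$. Every component of a specialization of a rational curve is rational, and the degree of a cycle is preserved by specialization. So all components of $T_0$ are neutral, by Lemma \ref{neutral}. Let $U$, $U_0$ and $\beta$ be given by Proposition \ref{beta}.

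Now take a loop $\gamma$ as in Lemma \ref{loops}, very close to $(s_0,b_0)$. Since $t>0$ on $\gamma$, the functions $(\tau,F,t)$ define a map $\cX_\gamma\to U\cap\cX^+$, and we pull back $\beta$ along it. By continuity of cycles in the Chow variety, the supports of the $R_i$ over $\gamma$ map into $U_0$. Hence $\beta$ vanishes on the right side of \eqref{relation}.

The image of $Z_\gamma$ is $\varphi_*[E\times\gamma]$, and $\rho\eta$ has non-zero winding number on $\gamma$. By Proposition \ref{beta} ii), $\beta$ does not vanish on the left side. This is a contradiction.
\end{proof}

It remains to choose $E$ and $u$.

\begin{theorem}\label{main}
Let $X$ be a very general quintic threefold.
\begin{itemize}
\item[a)] No smooth curve of genus one and degree four on $X$ has its class in $\Rat(X)$. Such curves exist.
\item[b)] For every integer $d\geq1$, there is an integral curve on $X$ of geometric genus one and degree $3d+3$ whose class is not in the span of $\Rat(X)$ and of the curves of degree less than $2\sqrt d$.
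\item[c)] The vector space $\Cyc(X)/\Rat(X)$ has infinite dimension.
\end{itemize}
\end{theorem}
\begin{proof}
For a), let $u$ be a primitive cube root of unity and $E=\C/\Z[u]$. By \eqref{degree}, $e=4$. Since $1+u$ is a unit, the composition of $f$ with the sum map is an isomorphism, so $f$ is an embedding. Thus $Z_K$ is a smooth elliptic quartic. By Lemma \ref{transport}, $X$ contains such a curve, and every such curve on $X$ is obtained from $Z_K\subset X_K$ by a field isomorphism. Now apply Proposition \ref{norelation}.

For b), let $u=\sqrt{-d}$ and $E=\C/\Z[u]$. Then $e=3d+3$ and $b(E)=2\sqrt d$. Apply Proposition \ref{norelation} and Lemma \ref{transport} again.

If $\Cyc(X)/\Rat(X)$ had finite dimension, it would be spanned by curves of bounded degree. This contradicts b) for large $d$, and proves c).
\end{proof}

\begin{corollary}
On a very general quintic threefold $X$, the homologically trivial combinations of rational curves form a subspace of infinite codimension in $\Griff(X)_\Q$.
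\end{corollary}
\begin{proof}
Since $X$ contains a line, the map $\Griff(X)_\Q\to\Cyc(X)/\Rat(X)$ is surjective. Its kernel is the subspace in question.
\end{proof}

\begin{corollary}
For a very general quintic threefold $X$, the space $\CH_1(X)\otimes\Q$ is not spanned by the rational curves together with the members of finitely many algebraic families of curves.
\end{corollary}
\begin{proof}
It surjects onto $\Cyc(X)/\Rat(X)$, and the members of a connected family all have the same image there.
\end{proof}

\end{document}
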